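\documentclass[11pt]{article}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newenvironment{cpf}{\begin{trivlist}\item[]{\em Proof of claim.}}{\hfill$\diamond$\end{trivlist}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\H{{\mathcal H}}
\def\cP{{\mathcal P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\prob}{\mathbb P}
\DeclareMathOperator{\avg}{\mathbb E}
\DeclareMathOperator{\clip}{clip}
\allowdisplaybreaks

\title{On the hardness of K-means clustering beyond the coverage bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In~\cite{DKW}, lower bounds on the K-means objective are certified by expressing it through pairwise distances and adding up clique inequalities with explicit multipliers. We use a certificate that is also based on pairwise distances to study the approximability of the problem. The largest inapproximability factor in the literature on Euclidean K-means is $1+1/e<1.368$. It comes from maximum coverage and is conditional on the Johnson Coverage Hypothesis. We show that this factor is not the approximation threshold: if the Unique Games Conjecture holds and NP has no randomized quasi-polynomial time algorithms, then K-means cannot be approximated within $1.39$ in polynomial time. The factor previously derived from the Unique Games Conjecture was $1.07$. Our construction also raises the inapproximability factor of Euclidean K-median from $1.08$ to $1.15$, and gives an unconditional integrality gap of $1.63$ for the linear programming (LP) and semidefinite programming (SDP) relaxations of K-means combined.
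\end{abstract}

\section{Introduction}

Given points $x^1,\dots,x^n\in\R^m$, not necessarily distinct, and an integer $K$, K-means clustering is the problem
\begin{equation}\label{kmeans}
\min_{c^1,\dots,c^K\in\R^m}\ \sum_{i=1}^n\min_{k\in[K]}\|x^i-c^k\|^2 .
\end{equation}
Dropping the square gives K-median clustering. Throughout, $K$ and $m$ are part of the input and centers may be placed anywhere. Write $d_{ij}=\|x^i-x^j\|^2$. For weights $w_i\ge0$ with sum $W>0$ we have
\begin{equation}\label{pair}
\min_{c}\ \sum_i w_i\|x^i-c\|^2=\frac1{2W}\sum_{i,j}w_iw_jd_{ij},
\end{equation}
and the minimum is attained at the weighted mean. Hence Problem~\eqref{kmeans} amounts to minimizing $\frac12\sum_{i,j}d_{ij}X_{ij}$ over the \emph{partition matrices} $X=\sum_k|\Gamma_k|^{-1}{\bf 1}_{\Gamma_k}{\bf 1}_{\Gamma_k}^T$, where $\Gamma_1,\dots,\Gamma_K$ is a partition of $[n]$. De Rosa and Khajavirad~\cite{DK} relax this problem to an LP over symmetric nonnegative matrices with unit row sums and trace $K$ that satisfy the clique inequalities
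\begin{equation}\label{clique}
\sum_{j\in S}X_{ij}\le X_{ii}+\sum_{j,l\in S:\,j<l}X_{jl},\qquad i\in[n],\ S\subseteq[n]\setminus\{i\}.
\end{equation}
De Rosa, Khajavirad and Wang~\cite{DKW} prove the optimality of given clusterings by building explicit dual certificates from these inequalities. Such a certificate bounds the cost of all clusterings at once, which is also what the soundness part of a hardness proof has to do. Our certificate shares with theirs the pairwise form~\eqref{pair} of the objective.

\subsection{Approximability of K-means clustering}

The best approximation factor in the literature on Problem~\eqref{kmeans} is $11/3+\eps$~\cite{Byrka}, which improves on $3+\ln2+\eps$~\cite{Anand}. The problem is APX-hard~\cite{ACKS,LSW}. It is NP-hard to approximate within $1.06$~\cite{CKL}, and within $1.07$ under the Unique Games Conjecture (UGC)~\cite{CK}. The work closest to ours is that of Cohen-Addad, Karthik and Lee~\cite{CKL}. Under their Johnson Coverage Hypothesis, they rule out every factor below $1+1/e$ for K-means, and the factor $1.08$ for K-median.

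The constant $1+1/e$ comes from maximum coverage~\cite{Feige}. On a no-instance, a $1/e$ fraction of the points is left uncovered. These points pay twice the usual cost at \emph{backup} centers, each of which serves so many points that the number of backups is negligible. For metric K-median, the corresponding coverage bound $1+2/e$ was recently shown to be the exact threshold~\cite{OpenAI}. One may therefore ask whether the coverage bound is the threshold for Problem~\eqref{kmeans} too.

We give a negative answer under the following assumption.
\begin{itemize}
\item[(A)] The UGC~\cite{Khot} holds, and ${\rm NP}\not\subseteq{\rm BPTIME}(2^{{\rm polylog}\,n})$.
\end{itemize}
In our inputs each point lies in $D$ candidate clusters, and a backup center serves only about $D$ clusters well. Backups then use up part of the budget $K$. This gains a term of order $1/D$ in the hardness factor. Coverage with bounded $D$ is easier, which loses a term of the same order. We need a sharp certificate to show that the gain is the larger of the two.

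\vspace{0.1in}
The paper makes the following contributions:
\begin{itemize}[leftmargin=*]
\item[(i)] We construct a dual certificate that bounds the value of an arbitrary center to a subset of a Hamming space with at most $D$ words on each line (see Proposition~\ref{cert}).
\item[(ii)] We embed a hard coverage problem into Euclidean space so that the neighborhood of every center looks like such a subset (see Lemma~\ref{sample} and Proposition~\ref{lower}).
\item[(iii)] Under Assumption~(A), no polynomial-time algorithm approximates K-means within $1.39$, or K-median within any constant factor below $1+(\sqrt2-1)/e>1.15$ (see Proposition~\ref{main}).
\item[(iv)] With no assumption, the LP containing all inequalities~\eqref{clique} has integrality gap at least $1.63$, even when it is combined with the Peng--Wei SDP~\cite{PW} (see Proposition~\ref{gap}).
\end{itemize}
Our reduction is randomized and takes quasi-polynomial time. We do not determine the approximation threshold itself.

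\subsection{Organization}
Section~\ref{sec:cert} contains the certificate, and Section~\ref{sec:input} describes the inputs. We prove the hardness results in Section~\ref{sec:hard} and the integrality gap in Section~\ref{sec:gap}. One technical lemma from Section~\ref{sec:input} is proved in Section~\ref{sec:app}.

\section{A dual certificate for a single center}\label{sec:cert}

Let $\Sigma$ and $U$ be finite sets. For a word $z\in\Sigma^U$, let $e(z)$ be the concatenation, over $u\in U$, of the unit vectors of $\R^\Sigma$ indexed by $z_u$. Then $\|e(z)-e(z')\|^2$ is twice the Hamming distance of $z$ and $z'$. An \emph{axis line} with direction $u$ consists of all words that agree with a given word outside coordinate $u$.

Fix an integer $D\ge2$ and a number $a>0$ with $Da^2<1$. For $r\ge0$, let $s(r)$ be the positive root of $s-a^2/s=1-Da^2-r$, and define
\[
\Lambda(r):=\max\{s(r)-a^2,0\},\qquad \kappa(r):=\frac{s(r)^2}{s(r)^2+a^2},\qquad \bar r:=2-(D+1)a^2 .
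\]
Then $s'=-\kappa$, and $\Lambda$ is positive exactly on $[0,\bar r)$. We set $\Lambda(\infty)=0$. Since $s(0)\le1$, we have $\Lambda(0)\ge1-Da^2$. The multiplier $\kappa(r)$ is the price of bringing a word within squared distance $r$ of a center. The next result says that no center is worth more than one placed at a word.

\begin{proposition}\label{cert}
Suppose that $A\subseteq\Sigma^U$ has at most $D$ words on each axis line. Then every vector $c$ satisfies
\[
\sum_{z\in A}\Lambda\big(\|e(z)-c\|^2\big)\le\Lambda(0).
\]
\end{proposition}

\begin{proof}
For $w\in[0,1]$ let $\beta(w):=(1-Da^2)w+2a\sqrt{w(1-w)}-a^2$. The inequality $2a\sqrt{w(1-w)}\le(1-w)s+wa^2/s$ gives
\begin{equation}\label{leg}
\beta(w)-wr\le s(r)-a^2,\quad\text{with equality for }w=\kappa(r).
\end{equation}
In particular $\beta(w)\le\Lambda(0)$. For every $\lambda>0$ we also have
\begin{equation}\label{amgm}
\beta(w)\le(1-Da^2)w+\lambda w(1-w)+a^2(1/\lambda-1).
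\end{equation}

Let $r_z:=\|e(z)-c\|^2$. We may assume that $A\neq\emptyset$ and that $r_z<\bar r$ for all $z\in A$. Set $w_z:=\kappa(r_z)$ and $W:=\sum_zw_z$. By~\eqref{leg}, the quantity to be bounded is
\[
T:=\sum_z\beta(w_z)-\sum_zw_zr_z .
\]
Let $A_z$ be the set of words of $A$ at Hamming distance at most one from $z$, and let $C_z:=\sum_{z'\in A_z}w_{z'}$. Distinct words are at squared distance at least $2$, and words outside $A_z$ are at squared distance at least $4$ from $z$. So~\eqref{pair} yields
\begin{equation}\label{var}
\sum_zw_zr_z\ge\frac1W\sum_zw_z\big[(W-w_z)+(W-C_z)\big].
\end{equation}

First suppose that $W\ge1$, and set $\lambda_z:=(1+W-C_z)/W>0$. The right-hand side of~\eqref{var} equals
\[
W-1+\frac1W\sum_zw_z\big[(1-w_z)+(W-C_z)\big]\ \ge\ W-1+\sum_z\lambda_zw_z(1-w_z).
\]
Applying~\eqref{amgm} with $\lambda=\lambda_z$, we get
\begin{equation}\label{mid}
T\le1-Da^2W+a^2\sum_z\frac{C_z-1}{1+W-C_z}\le1-Da^2W+\frac{a^2}{W}\sum_{z\in A'}C_z(C_z-1),
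\end{equation}
where $A':=\{z\in A:C_z>1\}$. The second inequality uses $(C_z-1)(W-C_z)\ge0$ for $z\in A'$.

As in the clique inequalities~\eqref{clique}, we now charge the excess $C_z-1$ to pairs. Two distinct words $y,y'\in A$ satisfy $|A_y\cap A_{y'}|\le D$. Indeed, their common neighbors lie on one axis line if the words are adjacent, and there are at most two of them otherwise. Fix $y\in A$, and let $n_y:=|A'\cap A_y|$ and $\bar n_y:=\min\{n_y,D\}$. Then
\begin{align*}
\sum_{z\in A'\cap A_y}(C_z-1)&=\sum_{y'\ne y}w_{y'}\,|A'\cap A_y\cap A_{y'}|-(1-w_y)n_y\\
&\le\bar n_y(W-w_y)-\bar n_y(1-w_y)\le D(W-1).
\end{align*}
Multiplying by $w_y$ and summing over $y$ gives $\sum_{z\in A'}C_z(C_z-1)\le DW(W-1)$. By~\eqref{mid}, $T\le1-Da^2\le\Lambda(0)$.

Now suppose that $W<1$, and let $y$ be a word of largest weight. Drop the terms $W-C_z$ from~\eqref{var}, and apply~\eqref{amgm} with $\lambda=1$ to every $z\ne y$. This gives
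\[
T\le\beta(w_y)+\sum_{z\ne y}w_z\Big[1-Da^2+w_z\Big(\frac1W-1\Big)-\frac{w_y}W\Big]\le\beta(w_y)+(W-w_y)(1-Da^2-w_y).
\]
If $w_y\ge1-Da^2$, then $T\le\beta(w_y)\le\Lambda(0)$. Otherwise, \eqref{amgm} with $\lambda=1$ gives
\[
T\le w_y(2-Da^2-w_y)+(1-w_y)(1-Da^2-w_y)=1-Da^2\le\Lambda(0).\qedhere
\]
\end{proof}

\section{The construction of the input}\label{sec:input}

We combine a hard coverage problem with a space that looks locally like a Hamming space, and then pass to a sparse random subset.

\subsection{A coverage problem}

Let $V$ be a finite set. Let $\H$ be a distribution on $V^D$ that is invariant under permutations of the coordinates and has uniform marginals. We call $\H$ \emph{$\delta$-sound} if
\[
\avg_{\H}\prod_{i=1}^Df(v_i)\ge\big(\avg_{v\in V}f(v)\big)^D-\delta\qquad\text{for all }f:V\to[0,1].
\]
We call $S\subseteq V$ a \emph{$(p,\delta)$-cover} if $|S|\le p|V|$ and $\prob_\H(v_1,\dots,v_D\notin S)\le\delta$.

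We use the UGC in its usual regular form. An instance is a biregular bipartite graph with sides $\mathcal A,\mathcal B$ and a permutation $\pi_{\xi\zeta}$ of $[R]$ on each edge. A labeling satisfies an edge if $\pi_{\xi\zeta}$ maps the label of $\zeta\in\mathcal B$ to that of $\xi\in\mathcal A$. The conjecture says that for each $\gamma>0$ there is $R$ for which it is NP-hard to tell whether the largest satisfiable fraction of edges is at least $1-\gamma$ or at most $\gamma$. We also need the following result.

\begin{proposition}[Mossel~\cite{Mossel}; see also~\cite{AM}]\label{mossel}
Let $\Theta$ be a finite set, and let $\mu$ be a pairwise independent distribution on $\Theta^D$ with uniform marginals and full support. For every $\delta>0$ there are $\tau>0$ and $k_0$ with the following property, for all $R$. If all degree-$k_0$ influences of $f:\Theta^R\to[0,1]$ are below $\tau$, and $(\theta^1,\dots,\theta^D)\sim\mu^{\otimes R}$, then $|\avg\prod_if(\theta^i)-(\avg f)^D|\le\delta$.
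\end{proposition}

The next lemma is a standard application of the test of Austrin and Mossel~\cite{AM}.

\begin{lemma}\label{cover}
Assume the UGC. Let $D\ge3$, $p=1/(D-1)$ and $\delta>0$. Given $(V,\H)$, it is NP-hard to tell whether there is a $(p,\delta)$-cover or $\H$ is $\delta$-sound. The probabilities of $\H$ have a polynomially bounded common denominator.
\end{lemma}

\begin{proof}
We may assume that $\delta<1$ is rational. Draw a vector of $\{0,1\}^D$ that is all ones with probability $p^2$ and a uniform unit vector otherwise. Each entry is one with probability $p^2+(1-p^2)/D=p$, so the entries are pairwise independent. Let $\Theta=[D-1]$ and replace each zero by an independent uniform element of $\Theta\setminus\{1\}$. Finally, with probability $\delta/2$ replace the whole vector by a uniform one. The resulting law $\mu$ is symmetric and satisfies the hypotheses of Proposition~\ref{mossel}. Let $\tau,k_0$ correspond to the error $\delta/2$.

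Given a unique game, let $V=\mathcal B\times\Theta^R$. To sample from $\H$, pick a uniform $\xi\in\mathcal A$, independent uniform neighbors $\zeta_1,\dots,\zeta_D$ of $\xi$, and $(\theta^1,\dots,\theta^D)\sim\mu^{\otimes R}$. Output $v_i=(\zeta_i,\theta^i\circ\pi_{\xi\zeta_i})$ for $i\in[D]$.

Suppose that a labeling $l$ satisfies a $1-\gamma$ fraction of the edges. The set $S=\{(\zeta,\theta):\theta_{l(\zeta)}=1\}$ has density $p$, and it misses the sampled tuple with probability at most $D\gamma+\delta/2$.

Suppose instead that no labeling satisfies more than a $\gamma$ fraction. Given $f:V\to[0,1]$, let $f_\xi(\theta)$ be the average of $f(\zeta,\theta\circ\pi_{\xi\zeta})$ over the neighbors $\zeta$ of $\xi$. Call $\xi$ influential if $f_\xi$ has a coordinate of degree-$k_0$ influence at least $\tau$, and label $\xi$ by that coordinate. Label each $\zeta$ by a random one of the at most $2k_0/\tau$ coordinates with degree-$k_0$ influence at least $\tau/2$ on $f(\zeta,\cdot)$. By convexity of influences, each influential $\xi$ has at least a $\tau^2/(4k_0)$ fraction of its edges satisfied in expectation. So at most a $4k_0\gamma/\tau^2$ fraction of the vertices $\xi$ is influential. Proposition~\ref{mossel} and Jensen's inequality give
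\[
\avg_\H\prod_if(v_i)\ge\avg_\xi(\avg f_\xi)^D-\frac\delta2-\frac{4k_0\gamma}{\tau^2}\ge(\avg f)^D-\frac\delta2-\frac{4k_0\gamma}{\tau^2}.
\]
Both cases give the statement once $\gamma$ is small enough.
\end{proof}

\subsection{A small space that is locally a Hamming space}

We need polynomially many directions, so the Hamming space itself is too large. We divide it by a Reed--Muller code, as in the short code of Barak et al.~\cite{Short}; see also~\cite{GVZ}.

\begin{proposition}[Theorem~1 in~\cite{BKSSZ}]\label{rm}
There is an absolute constant $\eps_0\in(0,1)$ with the following property. Let $0\le j<\nu$, and let $f:\F_2^\nu\to\F_2$ have relative distance $\eta$ from the polynomials of degree at most $j$. Then $f$ has nonzero sum over a uniformly random affine subspace of dimension $j+1$ with probability at least $\eps_0\min\{2^j\eta,1\}$.
\end{proposition}

Given $\eps\in(0,1/8]$, fix constants $b,L,h$ such that
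\[
q:=2^b\ge D^2/\eps,\qquad L:=\lceil36b/\eps_0\rceil,\qquad 2^h\ge2L^2/\eps .
\]
For $\nu>h$, let $\Sigma=\F_2^b$, $U=\F_2^\nu$ and $t=2^\nu$. Let $\mathcal C\subseteq\Sigma^U$ consist of the words whose $b$ components are all polynomials of degree at most $\nu-h-1$. Every nonzero word of $\mathcal C$ has weight at least $2^{h+1}>4L$. The quotient $G:=\Sigma^U/\mathcal C$ has at most $q^{(\nu+1)^h}$ elements. We write $[z]$ for the class of $z$, and $|g|$ for the least weight of a word in the class $g$.

A \emph{line} of $G$ is the image of an axis line. Each line has $q$ elements, each element lies on $t$ lines, and two lines share at most one element. Let $\mathcal S$ be the set of affine subspaces of $U$ of codimension $h$. The word $\big(\sum_{u\in S}z_u\big)_{S\in\mathcal S}\in\Sigma^{\mathcal S}$ depends only on $g=[z]$. We let $\phi(g)$ be its image under $e$, multiplied by $\sqrt{2^h/|\mathcal S|}$.

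\begin{lemma}\label{host}
The squared distance $\|\phi(g)-\phi(g')\|^2$ is always at most $2^{h+1}$, and it equals $2$ for distinct elements of a line. Moreover, let $g_0\in P\subseteq G$, and suppose that $\phi(P)$ has diameter less than $6$. Then each $g\in P$ can be written as $g_0+[z(g)]$, with $z(g)$ of weight at most $L$, so that:
\begin{itemize}
\item[(i)] elements of $P$ on a common line are mapped to a common axis line with the same direction;
\item[(ii)] $\big|\,\|\phi(g)-\phi(g')\|^2-\|e(z(g))-e(z(g'))\|^2\big|\le\eps$ for all $g,g'\in P$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z$ be a word of weight $j=|g-g'|$ in the class $g-g'$. We have
\[
\|\phi(g)-\phi(g')\|^2=2^{h+1}\,\prob_{S\in\mathcal S}\Big(\sum_{u\in S}z_u\ne0\Big).
\]
A random $S$ contains a given point with probability $2^{-h}$, and two given points with probability at most $2^{-2h}$. The sum is zero if $S$ misses the support of $z$, and nonzero if $S$ meets it exactly once. Hence
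\begin{equation}\label{loc}
2j-2j(j-1)2^{-h}\le\|\phi(g)-\phi(g')\|^2\le2j ,
\end{equation}
and the first sentence of the lemma follows.

Some component of $z$ differs from every polynomial of degree at most $\nu-h-1$ in at least $j/b$ places. Proposition~\ref{rm} thus gives $\|\phi(g)-\phi(g')\|^2\ge\eps_0\min\{j/b,2^{h+1}\}$. Consequently $|g-g'|\le L$ for all $g,g'\in P$. Let $z(g)$ be a lightest word of $g-g_0$. A class contains at most one word of weight at most $2L$, so $z(g)-z(g')$ is the lightest word of $g-g'$. This proves (i), and (ii) follows from~\eqref{loc}.
\end{proof}

\subsection{The data points}

Let $(V,\H)$ be given. Let $\Delta\ge|V|^{D+1}$ be a large power of two, and set
\[
t=\Delta^{2D-1},\qquad\rho=\Delta^{-2},\qquad\Omega=G\times V,\qquad N=\rho|\Omega| .
\]
Then $t\rho^{D-1}=\Delta$, $t\rho^D=1/\Delta$, $N\ge\Delta$ and $\log|\Omega|={\rm polylog}\,\Delta$. From now on, $o(1)$ refers to $\Delta\to\infty$ with $D$ and $\eps$ fixed, and \emph{with high probability} means with probability $1-o(1)$. The constants in $O(\eps)$ depend only on $D$ and $a$.

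Form $\Xi\subseteq\Omega$ by keeping each element independently with probability $\rho$. We call $(g,v)\in\Xi$ a \emph{site} with position $g$ and label $v$. A site is \emph{crowded} if another site has the same position, or if some line through its position carries more than $D$ sites.

Define a distribution $\cP$ on $\Omega^D$ as follows. Choose a uniform line, then distinct uniform elements $g_1,\dots,g_D$ of it, and independently $(v_1,\dots,v_D)\sim\H$. Output $((g_1,v_1),\dots,(g_D,v_D))$. This distribution is symmetric and has uniform marginals. For each tuple $E$ in the support of $\cP$ that consists of uncrowded sites, we create the data point
\[
x=\frac1D\sum_{i=1}^D\phi(g_i)\qquad\text{with weight }\rho^{-D}\cP(E),
\]
and we call the entries of $E$ the sites of $x$. By Lemma~\ref{host}, these sites form a regular simplex, and $x$ is at squared distance
\[
\sigma:=1-1/D
\]
from each of them. The data points on any one line have total weight at most
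\begin{equation}\label{linew}
\rho^{-D}\,\frac{q}{t|G|}=\frac{q|V|}{\Delta N}.
\end{equation}
The weights are proportional to the probabilities of $\H$, so they can be realized by repeating points. After a common rescaling all coordinates are rational. All costs below are weighted costs.

\begin{lemma}\label{sample}
The following hold with high probability.
\begin{itemize}
\item[(i)] We have $|\Xi|=(1+o(1))N$, and the data points have total weight $1+o(1)$.
\item[(ii)] For every $g\in G$, at most $\sqrt\Delta$ lines through $g$ carry $D$ or more sites at positions other than $g$.
\item[(iii)] For every $g\in G$ and $u\in U$, at most $\sqrt\Delta$ lines with direction $u$ meet $\{g':|g'-g|\le1\}$ and carry $D$ or more sites.
\item[(iv)] If $S$ is a fixed $(p,\delta)$-cover, then at most $(p+\eps)N$ sites have their label in $S$, and the data points with no such site have weight at most $\delta+o(1)$.
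\item[(v)] If $\H$ is $\eps$-sound, then for every $F\subseteq\Xi$ the data points with all their sites in $F$ have weight at least $(|F|/N)^D-O(\eps)$.
\end{itemize}
\end{lemma}

We prove this lemma in the Appendix.

\section{Hardness of approximation}\label{sec:hard}

\subsection{A lower bound on the cost of every clustering}

With the notation of Section~\ref{sec:cert}, define
\begin{equation}\label{Jdef}
J:=\int_0^{\bar r}\kappa(r)^{D/(D-1)}\,dr=\int_{a^2}^{s(0)}\Big(1+\frac{a^2}{s^2}\Big)^{-1/(D-1)}ds .
\end{equation}

\begin{proposition}\label{lower}
Suppose that $\H$ is $\eps$-sound, that the conclusions of Lemma~\ref{sample} hold, and that $\Delta$ is large. Let $p\le1/2$ and $K\le(p+\eps)N$. Then any $K$ centers have K-means cost at least
\begin{equation}\label{lbmeans}
\sigma+(1-p)^D\,\frac{\Lambda(0)^D}{J^{D-1}}-O(\eps),
\end{equation}
and K-median cost at least
\begin{equation}\label{lbmed}
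\sqrt\sigma+(1-p)^D\big(\sqrt{\sigma+1}-\sqrt\sigma\big)-O(\eps).
\end{equation}
\end{proposition}

\begin{proof}
We first describe a single center by its distances to the sites.

\begin{claim}\label{one}
For every center $c$ there are numbers $r^c_\omega\in[0,\infty]$, $\omega\in\Xi$, that do not depend on $a$ and satisfy $\sum_\omega\Lambda(r^c_\omega)\le\Lambda(0)$. Moreover, all data points $x$ outside a set of weight $o(1/N)$ satisfy
\begin{equation}\label{level}
\|x-c\|^2\ge\sigma+\min\Big\{2,\ \min_{\omega\text{ site of }x}r^c_\omega\Big\}-7\eps .
\end{equation}
\end{claim}

\begin{cpf}
Let $Q$ be the set of data points within squared distance $3$ of $c$. All other points satisfy~\eqref{level}, so we may assume $Q\ne\emptyset$. Let $P$ be the set of positions of the sites of points in $Q$. The diameter of $\phi(P)$ is at most $2\sqrt3+2<6$. Fix $g_0\in P$ and apply Lemma~\ref{host}. For $x\in Q$, let $\tilde x$ be the mean of $e(z(g))$ over the positions $g$ of its sites.

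In both spaces, the squared distance between two data points equals the average squared distance between their sites minus $2\sigma$. Hence $\|\tilde x-\tilde x'\|^2\le\|x-x'\|^2+\eps$ on $Q$. By~\eqref{pair}, for every probability vector $w$ on $Q$ the mean $\tilde c=\sum_xw_x\tilde x$ satisfies $\sum_xw_x(\|\tilde x-\tilde c\|^2-\|x-c\|^2)\le\eps$. As in the proof of Kirszbraun's theorem, the minimax theorem then gives one point $\tilde c\in{\rm conv}\{\tilde x:x\in Q\}$ with
\begin{equation}\label{kirs}
\|\tilde x-\tilde c\|^2\le\|x-c\|^2+\eps\qquad\text{for all }x\in Q .
\end{equation}
Set $r^c_\omega:=\|e(z(g))-\tilde c\|^2$ if $\omega=(g,v)$ is a site of a point in $Q$, and $r^c_\omega:=\infty$ otherwise. The sites with finite values are uncrowded, so their words are distinct and at most $D$ of them lie on an axis line. Proposition~\ref{cert} gives $\sum_\omega\Lambda(r^c_\omega)\le\Lambda(0)$.

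Each block $\tilde c^u$, $u\in U$, is a probability vector on $\Sigma$, and $\sum_u(1-\tilde c^u_0)\le L$. So the set $I:=\{u:\tilde c^u_0<1-\eps\}$ has at most $L/\eps$ elements. Take $x\in Q$ on a line with direction $u$. Let $z^x$ be the word of the corresponding axis line with $z^x_u=0$, and let $j$ be the number of nonzero coordinates of $z^x$ outside $I$. Each of these coordinates contributes at least $2(1-\eps)^2\ge2-4\eps$ to both $\|\tilde x-\tilde c\|^2$ and $\|e(z^x)-\tilde c\|^2$.

Suppose that $u\in I$. If $j\ge2$, then $\|\tilde x-\tilde c\|^2\ge4-8\eps\ge\sigma+2$, and~\eqref{level} follows from~\eqref{kirs}. If $j\le1$, then the line of $x$ meets $\{g':|g'-g_0-[z]|\le1\}$ for some word $z$ supported in $I$. By Lemma~\ref{sample}(iii), this happens for at most $|I|q^{|I|}\sqrt\Delta$ lines.

Suppose that $u\notin I$. The block $\tilde x^u$ has $D$ entries equal to $1/D$, and so
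\[
\|\tilde x-\tilde c\|^2-\|e(z^x)-\tilde c\|^2=\frac1D-1+2\tilde c^u_0-2\langle\tilde x^u,\tilde c^u\rangle\ge\sigma-2\eps .
\]
With~\eqref{kirs}, this gives~\eqref{level} if $z^x$ is the word of a site of $x$, and also if $j\ge1$. In the remaining case $z^x$ is supported in $I$, and the line of $x$ passes through $g_0+[z^x]$ and carries $D$ sites at other positions. By Lemma~\ref{sample}(ii), this happens for at most $q^{|I|}\sqrt\Delta$ lines.

Thus~\eqref{level} can fail only on a constant multiple of $\sqrt\Delta$ lines. By~\eqref{linew} and $|V|\le\Delta^{1/3}$, their total weight is $o(1/N)$, uniformly in $c$.
\end{cpf}

Let $r_\omega$ be the minimum of $r^c_\omega$ over the $K$ centers. For $r\in[0,2)$, define $F_r:=\{\omega\in\Xi:r_\omega>r\}$ and $y(r):=|F_r|/N$. The exceptional sets of Claim~\ref{one} have total weight $o(1)$. By Lemma~\ref{sample}(i) and (v), the K-means cost and the K-median cost are therefore at least
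\begin{equation}\label{layer}
\sigma+\int_0^2y(r)^D\,dr-O(\eps)\qquad\text{and}\qquad\sqrt\sigma+\int_0^2\frac{y(r)^D}{2\sqrt{\sigma+r}}\,dr-O(\eps),
\end{equation}
respectively. Summing the certificates of the centers gives
\[
\int_0^{\bar r}\kappa(r)\,|\Xi\setminus F_r|\,dr=\sum_{\omega\in\Xi}\Lambda(r_\omega)\le K\Lambda(0).
\]
Since $\int_0^{\bar r}\kappa=\Lambda(0)$, it follows that
\begin{equation}\label{budget}
\int_0^{\bar r}\kappa(r)y(r)\,dr\ge(1-p-2\eps)\Lambda(0).
\end{equation}
By H\"older's inequality, the left-hand side is at most $(\int_0^2y^D)^{1/D}J^{(D-1)/D}$. Together with~\eqref{layer}, this proves~\eqref{lbmeans}.

The function $y$ does not depend on $a$. Letting $a\to0$ in~\eqref{budget} gives $\int_0^1y\ge1-p-2\eps$, and so $\int_0^1y^D\ge(1-p)^D-O(\eps)$. Both $y^D$ and $1/(2\sqrt{\sigma+r})$ are nonincreasing. Chebyshev's integral inequality on $[0,1]$ and~\eqref{layer} now give~\eqref{lbmed}.
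\end{proof}

\subsection{The inapproximability factors}

We can now prove the main result.

\begin{proposition}\label{main}
Under Assumption~(A), no randomized polynomial-time algorithm approximates Euclidean K-means clustering within a factor of $1.39$. Likewise, no such algorithm approximates Euclidean K-median clustering within a constant factor smaller than $1+(\sqrt2-1)/e$.
\end{proposition}

\begin{proof}
Fix $D\ge3$, $p=1/(D-1)$ and a small $\eps$. These determine $h$. Apply Lemma~\ref{cover} with $\delta=\eps2^{-h-1}$. Construct the data points of Section~\ref{sec:input} with $\Delta$ polynomial in $|V|$, and set $K=\lfloor(p+\eps)N\rfloor$. Since $|\Omega|=2^{{\rm polylog}\,\Delta}$, this takes quasi-polynomial time.

Suppose that there is a $(p,\delta)$-cover $S$. Place a center at $\phi(g)$ for each site $(g,v)$ with $v\in S$, and place any remaining centers in $\phi(G)$. By Lemma~\ref{sample}(iv), with high probability $K$ centers suffice, and all points outside a set of weight $\delta+o(1)$ are within squared distance $\sigma$ of a center. The other points are within squared distance $2^{h+1}$ of every center. So the K-means cost is at most $\sigma+2\eps$, and the K-median cost is at most $\sqrt\sigma+2\eps$.

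If $\H$ is $\delta$-sound, then Proposition~\ref{lower} applies with high probability. As $\eps$ is arbitrary, Assumption~(A) rules out every factor below
\begin{equation}\label{ratio}
1+\frac{(1-p)^D}{\sigma}\,\Lambda(0)\Big(\frac{\Lambda(0)}J\Big)^{D-1}
\end{equation}
for K-means, and every factor below $1+(1-p)^D(\sqrt{1+1/\sigma}-1)$ for K-median. The latter tends to $1+(\sqrt2-1)/e$ as $D\to\infty$.

To evaluate~\eqref{ratio}, take $D=11$ and $a=0.1$, so that $p=0.1$. Then $s(0)=(0.89+\sqrt{0.8321})/2$ and $0.891<\Lambda(0)<0.8911$. Let $\psi(u):=\ln(1+u^{-2})$. Substituting $s=au$ in~\eqref{Jdef} and using $1-e^{-x}\ge x-x^2/2$ for $x\ge0$, we obtain
\[
\Lambda(0)-J\ge0.1\int_{0.1}^9\big(1-e^{-\psi/10}\big)\,du\ge0.1\int_{0.1}^9\Big(\frac{\psi}{10}-\frac{\psi^2}{200}\Big)du .
\]
An antiderivative of $\psi$ is $u\psi(u)+2\arctan u$, which gives $\int_{0.1}^9\psi>2.369$. The substitution $u=\tan\vartheta$ and an integration by parts give $\int_0^\infty\psi^2=-8\int_0^{\pi/2}\ln\sin\vartheta\,d\vartheta=4\pi\ln2<8.711$. Also, $\int_0^{0.1}\psi^2\ge4\int_0^{0.1}\ln^2u\,du>4.762$. Hence $\int_{0.1}^9\psi^2<3.95$ and $\Lambda(0)-J>0.0217$, so $J/\Lambda(0)<0.9757$. The value of~\eqref{ratio} is therefore larger than
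\[
1+1.1\cdot0.9^{11}\cdot0.891\cdot0.9757^{-10}>1.393.\qedhere
\]
\end{proof}

\section{An integrality gap for the LP and SDP relaxations}\label{sec:gap}

The five-point input of~\cite{DKW} shows that the LP relaxation can have a gap of about $1.05$. For the standard facility location LP of K-means, a gap of $1.2157$ is proved in~\cite{GORSV}. With $D=2$, our construction gives a larger gap for both.

\begin{proposition}\label{gap}
There is an input for which the optimal value of Problem~\eqref{kmeans} exceeds $1.63$ times the minimum of $\frac12\sum_{i,j}d_{ij}X_{ij}$ over the positive semidefinite nonnegative matrices $X$ that have unit row sums and trace $K$ and satisfy all inequalities~\eqref{clique}.
\end{proposition}

\begin{proof}
Let $D=2$, $p=1/2$ and $|V|=1$. The only distribution on $V^2$ is $0$-sound, and all data points have the same weight. Take $\Delta$ large, fix an outcome satisfying Lemma~\ref{sample}, and set $K=\lceil|\Xi|/2\rceil$. By~\eqref{linew}, $n\ge K$.

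Let $\Gamma_\omega$ be the set of data points that have $\omega$ as a site, and define
\[
X^0:=\frac12\sum_{\omega:\,\Gamma_\omega\ne\emptyset}\frac1{|\Gamma_\omega|}{\bf 1}_{\Gamma_\omega}{\bf 1}_{\Gamma_\omega}^T .
\]
Each summand is nonnegative and positive semidefinite. It satisfies~\eqref{clique} because $j\le1+\binom j2$ for every integer $j\ge0$. Each point has two sites, so $X^0$ has unit row sums, and its trace is at most $K$. By~\eqref{pair}, its objective value is at most $n\sigma$. The identity matrix has trace $n$ and objective value zero. Hence some convex combination of the two matrices is feasible, with value at most $n\sigma$.

By Proposition~\ref{lower}, the gap is at least $1+\Lambda(0)^2/(2J)-O(\eps)$. For $a=0.3$ we have $s(0)=(0.82+\sqrt{1.0324})/2$ and $\Lambda(0)>0.828$, while
\[
J=\Lambda(0)-a\big(\arctan(s(0)/a)-\arctan a\big)<0.5391 .
\]
So the gap exceeds $1.635-O(\eps)$.
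\end{proof}

Opening one half of a center at each site shows that the same bound holds for the facility location LP with unrestricted centers.

Two questions remain. Our reduction is quasi-polynomial only because of the size of $G$, so a polynomial-size space with the properties used here would make it polynomial. More importantly, the approximation threshold of K-means is still undetermined.

\section{Appendix: Proof of Lemma~\ref{sample}}\label{sec:app}

Part (v) is a subsampling statement in the spirit of~\cite{BHHS}. Its proof uses small fingerprints, as in the container method~\cite{BMS,ST}.

We use Janson's inequality~\cite[Theorem~2.14]{JLR} in the following form. Let $Z=\sum_Ew_E{\bf 1}[E\subseteq\Xi]$ with rational $w_E\ge0$, and let $\bar Z=\sum_{E\cap E'\ne\emptyset}w_Ew_{E'}\prob(E\cup E'\subseteq\Xi)$. Then $\prob(Z\le\avg Z-\eps)\le\exp(-\eps^2/(2\bar Z))$. The weighted form follows from the unweighted one by repeating sets, and it extends to real weights by continuity. Note also that the variance of $Z$ is at most $\bar Z$.

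\begin{proof}
For $f:\Omega\to[0,1]$ define
\[
\Phi(f):=\rho^{-D}\sum_{E\subseteq\Xi}\cP(E)\prod_{\omega\in E}f(\omega),\qquad M(f):=\frac1N\sum_{\omega\in\Xi}f(\omega).
\]
Two independent tuples drawn from $\cP$ intersect with probability at most $D^2/|\Omega|$. They share two or more elements only if they lie on the same line, which has probability $q/(t|G|)$. Hence, for $Z=\Phi(f)$ and large $\Delta$,
\[
\bar Z\le\frac{D^2}{\rho|\Omega|}+\frac{q}{\rho^Dt|G|}=\frac{D^2}N+\frac{q|V|}{\Delta N}\le\frac{D^2+1}N .
\]
So, for each fixed $f$, both $\Phi(f)$ and $M(f)$ are within $o(1)$ of their means with high probability. Moreover, Janson's and Chernoff's inequalities give a constant $c_1>0$, depending only on $D$ and $\eps$, such that
\begin{equation}\label{tail}
\prob\big(\Phi(f)<\avg\Phi(f)-\eps\ \text{ or }\ M(f)>\avg M(f)+\eps\big)\le2e^{-c_1N}.
\end{equation}

\smallskip\noindent{\bf Step 1.} {\em Parts (i)--(iv).}
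A given line carries $D$ or more sites with probability at most $(q|V|\rho)^D$, and $t(q|V|\rho)^D=(q|V|)^D/\Delta=o(1)$. Condition on $E\subseteq\Xi$. A given entry of $E$ can be crowded only if the line of $E$ carries a further site, or if another line through its position carries $D$ sites at other positions. This has probability at most $q|V|\rho+t(q|V|\rho)^D=o(1)$. By Markov's inequality, with high probability the tuples containing a crowded site contribute $o(1)$ to $\Phi(1)$. Part (i) follows by taking $f=1$. Part (iv) follows by taking for $f$ the indicator of $G\times S$ and that of its complement.

In each of (ii) and (iii) we count at most $1+tq$ events. They are independent, since they involve disjoint sets of positions, and their expected number is $o(1)$. So more than $\sqrt\Delta$ of them occur with probability at most $2^{-\sqrt\Delta}$. A union bound over the $2^{{\rm polylog}\,\Delta}$ choices of $g$ and $u$ proves (ii) and (iii).

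\smallskip\noindent{\bf Step 2.} {\em If $\H$ is $\eps$-sound, then every fixed $f$ satisfies}
\begin{equation}\label{dense}
\avg\Phi(f)\ge(\avg M(f))^D-2\eps .
\end{equation}
We have $\avg\Phi(f)=\avg_\cP\prod_if(g_i,v_i)$. Drawing the $g_i$ independently from the line $\ell$ changes this value by at most $D^2/q\le\eps$. It then becomes $\avg_\ell\avg_\H\prod_if_\ell(v_i)$, where $f_\ell(v):=\avg_{g\in\ell}f(g,v)$. Soundness and Jensen's inequality give~\eqref{dense}.

\smallskip\noindent{\bf Step 3.} {\em A small family of functions.}
Let $\alpha:=\Delta^{-1/D}$. For $\omega\in\Omega$ and $Y\subseteq\Omega$ define
\begin{align*}
B_\omega(f)&:=\rho^{1-D}\,\avg_\cP\Big[\prod_{i\ge2}f(\omega_i){\bf 1}[\omega_i\in\Xi]\ \Big|\ \omega_1=\omega\Big],\\
\hat B_\omega(Y)&:=(\alpha\rho)^{1-D}\,\prob_\cP\big(\omega_2,\dots,\omega_D\in Y\mid\omega_1=\omega\big).
\end{align*}
Split $B_\omega(1)$ according to the $t$ lines through the position of $\omega$. This writes it as a sum of independent terms in $[0,1/\Delta]$ with total mean $1$. By Chernoff's inequality, with high probability $B_\omega(1)\le2$ for all $\omega\in\Omega$.

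Let $\clip$ denote the projection of $\R$ onto $[0,1]$. For $|Y|\le4\alpha N$ and $\lambda\in\eps\mathbb Z\cap[0,D]$, define
\[
f_{Y,\lambda}(\omega):=\clip\Big(\frac{\lambda-D\hat B_\omega(Y)}{2\eps}\Big),\qquad\omega\in\Omega .
\]
This family does not depend on $\Xi$. Since $\alpha\log|\Omega|=o(1)$, it has $e^{o(N)}$ members. By~\eqref{tail} and~\eqref{dense}, with high probability every member satisfies
\begin{equation}\label{family}
\Phi(f_{Y,\lambda})-\lambda M(f_{Y,\lambda})\ge\min_{y\in[0,1]}(y^D-\lambda y)-O(\eps).
\end{equation}

\smallskip\noindent{\bf Step 4.} {\em Part (v).}
Fix $\Xi$ for which all of the above events hold. In particular $\Phi(1)\le2$ and $M(1)\le2$. Fix $\lambda\in\eps\mathbb Z\cap[0,D]$, and let $f$ minimize $\Phi(f)-\lambda M(f)+\eps M(f^2)$. The function $\Phi$ is multilinear, and its derivative in $f(\omega)$ is $DB_\omega(f)/N$ for $\omega\in\Xi$. Optimality in each coordinate therefore gives
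\[
f(\omega)=\clip\Big(\frac{\lambda-DB_\omega(f)}{2\eps}\Big)\qquad\text{for all }\omega\in\Xi .
\]
Form $Y$ by keeping each $\omega\in\Xi$ independently with probability $\alpha f(\omega)$. Splitting by lines again, $\hat B_\omega(Y)$ is a sum of independent terms in $[0,\Delta^{-1/D}]$ with total mean $B_\omega(f)\le2$. By Bernstein's inequality, it deviates from its mean by more than $\eps^2$ with probability at most $2\exp(-\eps^4\Delta^{1/D}/6)=o(1/|\Omega|)$. Also, $|Y|\le4\alpha N$ with probability at least $1/2$. So for some $Y$ of this size we have $|f-f_{Y,\lambda}|\le D\eps/2$ on all of $\Xi$.

Replacing $f$ by $f_{Y,\lambda}$ changes $\Phi$ and $M$ by $O(\eps)$. By the minimality of $f$ and~\eqref{family}, every $F\subseteq\Xi$ satisfies
\[
\Phi({\bf 1}_F)-\lambda|F|/N\ge\min_{y\in[0,1]}(y^D-\lambda y)-O(\eps).
\]
Let $y_F:=\min\{1,|F|/N\}$, and choose $\lambda$ within $\eps$ of $Dy_F^{D-1}$. Convexity of $y^D$ and part (i) give $\Phi({\bf 1}_F)\ge(|F|/N)^D-O(\eps)$. By Step~1, removing the tuples that contain a crowded site costs only $o(1)$. This proves (v).
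\end{proof}

\end{document}
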